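\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{enumitem}
\usepackage[T1]{fontenc}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ehk}{e_{\mathrm{HK}}}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notn}[Thm]{Notation}
\newtheorem{Discu}[Thm]{Discussion}
\theoremstyle{remark}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Rem}[Thm]{Remark}
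\newtheorem{Ques}[Thm]{Question}
\newtheorem{Step}{Step}
\numberwithin{equation}{Thm}

\title[Limits of Hilbert--Kunz multiplicities]{Uniform bounds for Chow forms and closedness of the set of Hilbert--Kunz multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hilbert--Kunz multiplicities of all Noetherian local rings of a given dimension and a given characteristic $p$ form a closed set of real numbers. No condition is placed on depth, reducedness, embedding dimension or residue field. The set is the closure of the set of values taken at closed points of schemes of finite type over $\overline{\bF}_p$. The proof replaces a ring by a Chow form of bounded size, and rests on an estimate for the Hilbert--Kunz multiplicity of a Chow form whose constants depend only on the degree and the number of variables. The same estimate gives uniform adic continuity, and upper semi-continuity in families of cycles that need not be flat.
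\end{abstract}
\maketitle

Throughout, $p$ is a prime number, and $q$ and $Q$ are powers of $p$. Rings are commutative. For a tuple $z$ of elements of an $\bF_p$-algebra, $z^{[q]}$ is the ideal generated by the $q$th powers of its entries, and likewise for an ideal in place of $z$. Restriction of scalars along the $n$th power of Frobenius is written $F^n_*$, and length is written $l(-)$.

We fix an integer $d\geq 1$. The letter $k$ always stands for an algebraically closed field of characteristic $p$. Given $k$, we put
\[
A=k[[x_1,\ldots,x_d]],\qquad \fm=(x)=(x_1,\ldots,x_d),\qquad K=\Frac(A),
\]
and we let $A^+$ be the integral closure of $A$ in an algebraic closure $\overline K$ of $K$.

\section{Introduction}

\subsection{The subject}
Let $(R,\fn)$ be a Noetherian local $\bF_p$-algebra of dimension $d$. Monsky \cite{Mon83} showed that $l(R/\fn^{[Q]})/Q^d$ converges as $Q\to\infty$; the limit is the \emph{Hilbert--Kunz multiplicity} $\ehk(R)$. We are interested in the set
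\[
\cH_{d,p}=\{\ehk(R)\mid R\text{ is a Noetherian local }\bF_p\text{-algebra of dimension }d\}\subseteq\bR,
\]
and in the subset $\cH_{d,p}(e)$ that comes from rings of Hilbert--Samuel multiplicity $e(R)=e$.

The bottom of this set has been studied closely. Its least element is $1$, which characterizes the regular rings among the formally unmixed ones \cite{WY00}, and $1$ is an isolated point \cite{BE04,AE08}. Higher up the set is complicated. It can contain irrational numbers \cite{Bre13}. It can also accumulate from both sides: the singularities $xy=z^n$ have multiplicity $2-1/n$, while Monsky's quartics in characteristic $2$ have multiplicity $3+4^{-n}$ for unbounded $n$ \cite{Mon98}. So no chain condition holds in general, and the basic structural question is whether a limit of Hilbert--Kunz multiplicities is again one, in the same dimension. For log canonical thresholds on smooth varieties of characteristic zero, the corresponding statement is a theorem of de Fernex--Musta\c{t}\u{a} \cite{dFM09} and Koll\'ar \cite{Kol08}.

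The closest results we know concern a single ring or a single family. Polstra and Smirnov \cite{PS20} proved that $\ehk$ is adically continuous under perturbation of a parameter sequence in an $F$-finite Cohen--Macaulay ring, at an analytically reduced quotient. Smirnov \cite{Smi20} proved upper semi-continuity in certain families with reduced fibers. Both proofs control the convergence of Hilbert--Kunz functions by a discriminant, following \cite[\S 6]{HH90}.

For an arbitrary sequence of rings there is no such control. The embedding dimensions need not be bounded. Even when they are, the limit of the rings can have the wrong multiplicity: the rings
\[
R_n=k[[x,y,z,w]]/(z^2,\,zw,\,w^2,\,y^nz-x^nw)
\]
all have $\ehk(R_n)=2$, but they converge adically to $k[[x,y,z,w]]/(z,w)^2$, whose Hilbert--Kunz multiplicity is $3$. We answer the question by taking limits of cycles instead of limits of rings.

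\subsection{Summary of results}

\begin{Thm}[see Theorem \ref{thm:closed}]\label{thm:closedIntro}
The set $\cH_{d,p}$ is closed in $\bR$, and each $\cH_{d,p}(e)$ is compact.
\end{Thm}

In particular, among the local rings of given dimension, characteristic and Hilbert--Samuel multiplicity, some ring has the least Hilbert--Kunz multiplicity. The set $\cH_{d,p}$ does not grow if we allow multiplicities of arbitrary $\fn$-primary ideals (Remark \ref{rem:ideals}), so those form a closed set too.

\begin{Thm}[see Theorem \ref{thm:dense}]
The set $\cH_{d,p}(e)$ is the closure of the set of numbers $\ehk(R)$, where $R$ runs over the reduced local rings of dimension $d$ and multiplicity $e$ at closed points of schemes of finite type over $\overline{\bF}_p$.
\end{Thm}

Both theorems come from an estimate for \emph{Chow forms}. These are the polynomials in $A[u_1,\ldots,u_s,T]$ that factor as
\[
\Phi=\prod_{a=1}^e\,(T-u_1y_{a1}-\cdots-u_sy_{as}),\qquad y_{aj}\in A^+.
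\]
Such a form records a cycle of degree $e$ in affine $s$-space over $A$, and we write $h(\Phi)$ for the Hilbert--Kunz multiplicity of that cycle at the origin (Definition \ref{def:chow}).

\begin{Thm}[see Corollary \ref{cor:continuity}]\label{thm:contIntro}
There is an integer $\nu\geq1$, depending only on $e$ and $s$, with the following property. If $q>\nu$ and two Chow forms $\Phi,\Phi'\in A[u_1,\ldots,u_s,T]$ of degree $e$ are congruent modulo $\fm^{[q]}$, then
\[
|h(\Phi)-h(\Phi')|\leq \frac{2e^3s^2}{\log_2(q/\nu)}.
\]
\end{Thm}

The cycles may have multiple or inseparable components, and the constants do not involve $d$, $p$ or $k$.

\begin{Thm}[see Theorem \ref{thm:usc}]
In a family of Chow forms over a Noetherian $\bF_p$-algebra, the function $h$ is upper semi-continuous.
\end{Thm}

\subsection{The strategy}
In \S\ref{sec:chow} we show that the Hilbert--Kunz multiplicity of a ring of multiplicity $e$ is that of a Chow form of degree $e$ with $s=e$. The embedding dimension disappears because $A^+$ is flat over $A$ \cite{HH92}. This step is a form of the inequality between multiplicity and the colength of the tight closure of a parameter ideal; compare \cite{GN01,MQS20}.

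The uniform bound is proved in \S\ref{sec:unif}. We measure $h(\Phi)$ with \emph{models}: finite-dimensional modules that are nearly free over $A/\fm^{[q]}$ and on which $\Phi$ splits into linear factors. Frobenius pushforwards supply models, much as they supply lim Cohen--Macaulay sequences (see \cite{Ma23}). The point is that all models give nearly the same answer. On the tensor product of two models, $\Phi$ has two factorizations. We cut this module into pieces on each of which the factorizations agree, after reordering and raising to the $q$th power. The cuts are made by an approximate version of Fitting's lemma, and a pigeonhole argument over dyadic scales makes them cheap. No discriminant is needed.

In \S\ref{sec:appl} we take the limit of a sequence of Chow forms along an ultrafilter, as is done for power series in \cite{dFM09}; see also \cite{Sch10}. A model is a finite amount of linear algebra, so a model of the limit gives models of almost all terms of the sequence. One further difficulty comes from the imperfect field $K$: a Chow form over $K$ need not come from a cycle with integer coefficients (compare \cite[\S I.4]{Kol96}). We use a valuation to show that this does not happen to the limit.

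\subsection{Further directions}
We have no reason to think that the logarithmic rate in Theorem \ref{thm:contIntro} is optimal.

\begin{Ques}
Can the right hand side in Theorem \ref{thm:contIntro} be replaced by $C(d,e,s)/q$?
\end{Ques}

Although the constants are independent of $p$, Theorem \ref{thm:closedIntro} keeps $p$ fixed. Our method says nothing about limits as $p\to\infty$.

\section{Preliminaries}

\subsection{Multiplicities}

\begin{Fact}\label{fact:mult}
Let $(R,\fn)$ be a Noetherian local $\bF_p$-algebra of dimension $d$, let $I$ be $\fn$-primary, and let $N$ be a finite $R$-module. The following are in \cite{Mon83} and \cite[\S 3]{Hun13}, and in \cite[\S 14]{Mat86} for the Hilbert--Samuel multiplicity.
\begin{enumerate}[label=$(\roman*)$]
\item The limit $\ehk(I,N)=\lim_Q l(N/I^{[Q]}N)/Q^d$ exists. It is additive in short exact sequences and vanishes when $\dim N<d$.
\item\label{mult:assoc} We have $\ehk(I,N)=\sum_P l(N_P)\,\ehk(I,R/P)$, summed over the primes with $\dim R/P=d$. The same formula holds for the Hilbert--Samuel multiplicity.
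\item\label{mult:ineq} We have $e(R)/d!\leq\ehk(R)\leq e(R)$.
\item\label{mult:reg} If $R$ is regular, then $\ehk(I,N)=\operatorname{rank}(N)\,l(R/I)$.
\end{enumerate}
Both multiplicities are unchanged by a flat local map $R\to R'$ such that $\fn R'$ is the maximal ideal. We may therefore always complete $R$ and make its residue field algebraically closed.
\end{Fact}

\begin{Notn}\label{notn:lambda}
Every finite $A$-subalgebra $S$ of $A^+$ is a local domain with residue field $k$. Let $z$ be a finite tuple in $S$ that generates an ideal containing a power of $\fm$. Put
\[
\lambda(z)=\lim_Q\frac{\dim_k S/z^{[Q]}S}{\operatorname{rank}_A(S)\,Q^d}.
\]
By Fact \ref{fact:mult}\ref{mult:assoc}, enlarging $S$ does not change this number. So it depends only on the ideal $zA^+$, and it is invariant under $A$-automorphisms of $A^+$. It is $0$ for the unit ideal. By Fact \ref{fact:mult}\ref{mult:reg}, $\lambda(z)=\dim_kA/zA$ if $z$ has entries in $A$. In particular $\lambda(z)\leq1$ whenever $zA^+\supseteq\fm$.
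\end{Notn}

\subsection{The absolute integral closure}

\begin{Lem}\label{lem:fewgens}
Let $(R,\fn)$ be a finite $A$-subalgebra of $A^+$ of rank $e$. Then there are $z_1,\ldots,z_e\in\fn$ such that $\fn A^+=(x,z)A^+$.
\end{Lem}
\begin{proof}
The ring $A^+$ is flat over $A$ \cite[Theorem 5.15 and (6.7)]{HH92}. In a flat module over a local ring, elements that are linearly independent modulo the maximal ideal are linearly independent \cite[Theorem 7.10]{Mat86}. Since $R$ has rank $e$, its image in $A^+/\fm A^+$ has dimension at most $e$ over $k$. Take $z_1,\ldots,z_e\in\fn$ that span the image of $\fn$.
\end{proof}

\subsection{Products of linear forms}
Fix $s\geq1$ and variables $u=(u_1,\ldots,u_s)$ and $T$. A \emph{monic form} of degree $e$ over a ring $C$ is a homogeneous polynomial of degree $e$ in $C[u,T]$ in which $T^e$ has coefficient $1$. For $y=(y_1,\ldots,y_e)$ with $y_a=(y_{a1},\ldots,y_{as})\in C^s$, put
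\[
\Phi_y=\prod_{a=1}^e(T-u\cdot y_a).
\]
A monic form \emph{splits} over $C$ if it equals some $\Phi_y$. When $C$ is a field, the \emph{roots} $y_a$ are then unique up to order.

\begin{Lem}\label{lem:equations}
There are polynomials over $\bF_p$ in the coefficients of a monic form of degree $e$ with the following property: a monic form over a field of characteristic $p$ splits over the algebraic closure if and only if they all vanish.
\end{Lem}
\begin{proof}
Taking $u$ to be the $j$th unit vector turns $\Phi_y$ into a monic polynomial in $T$ that kills $y_{aj}$. Hence $y\mapsto\Phi_y$ is a finite morphism of affine spaces over $\bF_p$, and its image is closed.
\end{proof}

A monic form of degree $e$ over a field $E$ is \emph{determinantal} over $E$ if it equals $\det(T-\sum_ju_jZ_j)$ for some commuting $e\times e$ matrices $Z_1,\ldots,Z_s$ over $E$. For a maximal ideal $P$ of the polynomial ring $E[Z]=E[Z_1,\ldots,Z_s]$, let $\Psi_P$ be the determinantal form given by the action of the $Z_j$ on $E[Z]/P$. The usual formula for the norm gives
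\refstepcounter{Thm}
\begin{equation}\label{eq:norm}
\Psi_P=\prod_\tau\,(T-u\cdot\tau(Z))^{f},\tag{\theThm}
\end{equation}
where $\tau$ runs over the $E$-embeddings of $E[Z]/P$ in $\overline E$, and $f$ is the inseparable degree of $E[Z]/P$ over $E$.

\begin{Lem}\label{lem:det}
Let $\Phi$ be a monic form over a field $E$ of characteristic $p$. The following are equivalent.
\begin{enumerate}[label=$(\roman*)$]
\item\label{det:a} $\Phi$ is determinantal over $E$.
\item\label{det:b} $\Phi$ is a product of forms $\Psi_P$.
\item\label{det:c} $\Phi$ splits over $\overline E$, and the multiplicity of each root $y_a$ is divisible by the inseparable degree of $E(y_a)/E$.
\end{enumerate}
If $\Phi$ is determinantal over a separable extension $L$ of $E$, not necessarily algebraic, then it is determinantal over $E$.
\end{Lem}
\begin{proof}
A composition series of the $E[Z]$-module $E^e$ shows that \ref{det:a} implies \ref{det:b}, and direct sums give the converse. By \eqref{eq:norm}, \ref{det:b} implies \ref{det:c}. Conjugate roots of $\Phi$ have equal multiplicity, so \eqref{eq:norm} also shows that \ref{det:c} implies \ref{det:b}.

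For the last assertion, $\Phi$ splits over $\overline E\subseteq\overline L$ by Lemma \ref{lem:equations}. Let $E'$ be the separable closure of $E$ in $E(y_a)$. The extension $LE'/E'$ is separable, hence linearly disjoint from the purely inseparable extension $E(y_a)/E'$. Thus $[L(y_a):LE']=[E(y_a):E']$. These are the inseparable degrees of $L(y_a)/L$ and $E(y_a)/E$, so \ref{det:c} is the same condition over $L$ as over $E$.
\end{proof}

\section{Chow forms}\label{sec:chow}

\subsection{The multiplicity of a Chow form}

\begin{Def}\label{def:chow}
A \emph{Chow form} over $k$ is a monic form $\Phi\in A[u,T]$ that splits over $\overline K$. Its roots $y_1,\ldots,y_e$ have entries in $A^+$, by the proof of Lemma \ref{lem:equations}. We put
\[
h(\Phi)=\sum_{a=1}^e\lambda(x,y_a).
\]
We say that $\Phi$ is \emph{determinantal} if it is so over $K$, and \emph{transverse} if the coefficient of $T^{e-j}$ lies in $\fm^jA[u]$ for every $j$.
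\end{Def}

We have $0\leq h(\Phi)\leq e$ and $h(\Phi\Phi')=h(\Phi)+h(\Phi')$. Both properties in the definition pass to products.

\begin{Rem}
For $d,s\geq 2$, the form $T^p-u_1^px_1^{p+1}-u_2^px_2^{p+1}$ is a transverse Chow form that is not determinantal. Its root has multiplicity $p$ and generates an extension of inseparable degree $p^2$.
\end{Rem}

\begin{Lem}\label{lem:module}
Let $N$ be an $A[Z_1,\ldots,Z_s]$-module that is finite over $A$, and let $\Phi$ be the determinant of $T-u\cdot Z$ on $N\otimes_AK$. Then $\Phi$ is a determinantal Chow form, and
\[
h(\Phi)=\lim_Q\frac{\dim_kN/(x,Z)^{[Q]}N}{Q^d}.
\]
\end{Lem}
\begin{proof}
In short exact sequences $\Phi$ is multiplicative and the limit is additive. If $N$ is a torsion $A$-module, then $\Phi=1$ and both sides vanish. Using a prime filtration, we may thus assume that $N=A[z]\subseteq A^+$ with $Z$ acting as $z$. Let $r$ be the rank of $N$. The limit is then $r\lambda(x,z)$. By \eqref{eq:norm}, the $r$ roots of $\Phi$, counted with multiplicity, are conjugates of $z$. So the coefficients of $\Phi$ lie in $K\cap A^+=A$, and $h(\Phi)=r\lambda(x,z)$.
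\end{proof}

\subsection{From rings to forms and back}

\begin{Prop}\label{prop:ringToForm}
Let $R$ be a Noetherian local $\bF_p$-algebra of dimension $d$ and multiplicity $e$. Then, for some $k$ and for $s=e$, there is a transverse determinantal Chow form $\Phi$ of degree $e$ over $k$ with $h(\Phi)=\ehk(R)$.
\end{Prop}
\begin{proof}
We may assume that $(R,\fn)$ is complete with algebraically closed residue field $k$. We are free to multiply forms, and to increase $s$ by adding variables that do not occur. By Fact \ref{fact:mult}\ref{mult:assoc} we may therefore assume that $R$ is a domain.

Choose a coefficient field and a minimal reduction $(x_1,\ldots,x_d)$ of $\fn$. Then $R$ is finite of rank $e$ over $A=k[[x]]$, and we embed it in $A^+$. Take $z_1,\ldots,z_e$ as in Lemma \ref{lem:fewgens}, and apply Lemma \ref{lem:module} to $N=R$ with $Z$ acting as $z$. We get a determinantal Chow form $\Phi$ of degree $e$ with
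\[
h(\Phi)=e\,\lambda(x,z)=\ehk(R),
\]
where the second equality holds because $(x,z)A^+=\fn A^+$.

The $z_j$ are integral over the ideal $\fm A^+$, and so are their conjugates. Hence the coefficient of $T^{e-j}$ in $\Phi$ is a polynomial in $u$ whose coefficients are integral over $\fm^jA^+$. They lie in $A$, where $\fm^j$ is integrally closed, so they lie in $\fm^j$. Thus $\Phi$ is transverse.
\end{proof}

\begin{Prop}\label{prop:formToRing}
Let $A_0$ be either $A$ or the Henselization of $k[x]$ at the origin. Let $\Phi\in A_0[u,T]$ be a transverse Chow form of degree $e\geq1$ that is determinantal over $\Frac(A_0)$. Then there is a reduced, equidimensional, local, finite $A_0$-algebra $R$ of dimension $d$ with $e(R)=e$ and $\ehk(R)=h(\Phi)$.
\end{Prop}
\begin{proof}
By Lemma \ref{lem:det}, $\Phi=\Psi_{P_1}\cdots\Psi_{P_t}$ for maximal ideals $P_i$ of $\Frac(A_0)[Z]$, possibly with repetitions. Let $R_i$ be the image of $A_0[Z]$ in the residue field of $P_i$. Since $\Phi$ is transverse, taking $u$ to be the $j$th unit vector gives an equation of integral dependence of $Z_j\in R_i$ on the ideal $(x)$, with coefficients in $A_0$. Therefore $R_i$ is a finite local $A_0$-algebra with maximal ideal $(x,Z)$, and $(x)$ is a reduction of this ideal. So $e(R_i)$ is the rank of $R_i$, which is $\deg\Psi_{P_i}$. Lemma \ref{lem:module}, applied to $R_i\otimes_{A_0}A$, gives $\ehk(R_i)=h(\Psi_{P_i})$.

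Let $R$ be the fiber product of $R_1,\ldots,R_t$ over $k$. It is a reduced, local, finite $A_0$-algebra. As $d\geq1$, the kernels of the surjections $R\to R_i$ are distinct, and they are the minimal primes of $R$. Fact \ref{fact:mult}\ref{mult:assoc} now gives both equalities.
\end{proof}

\section{Uniform bound}\label{sec:unif}
In this section $e,s\geq1$ are fixed.

\subsection{Matching two factorizations}
The first lemma is our approximate version of Fitting's lemma.

\begin{Lem}\label{lem:fitting}
Let $C$ be a ring, $w\in C$, and $J\subseteq C$ an ideal generated by $s$ elements. Let $N$ be a $C$-module of finite length and put $N'=wN\oplus N/wN$. Then
\[
\left|l(N/JN)-l(N'/JN')\right|\leq s\left(l(wN)-l(w^2N)\right).
\]
\end{Lem}
\begin{proof}
Put $b=l(wN)-l(w^2N)$, and define $f:N\to N'$ by $f(n)=(wn,\,n+wN)$. The kernel of $f$ is the kernel of $w$ on $wN$, which has length $b$. Since $l(N)=l(N')$, the cokernel of $f$ has length $b$ as well. We have
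\[
l(JN)\leq l(Jf(N))+b\leq l(JN')+b.
\]
On the other hand, $JN'/Jf(N)$ is a quotient of $(N'/f(N))^{\oplus s}$, so $l(JN')\leq l(JN)+sb$.
\end{proof}

Let $\cD$ be the set of triples $(a,b,j)$ with $1\leq a,b\leq e$ and $1\leq j\leq s$. Given $y,y'\in(C^s)^e$ and $\gamma=(a,b,j)\in\cD$, put $\delta_\gamma=y_{aj}-y'_{bj}$. Call a subset $G\subseteq\cD$ \emph{blocking} if, for every permutation $\pi$ of $\{1,\ldots,e\}$, it contains a triple of the form $(a,\pi(a),j)$.

\begin{Lem}\label{lem:nilpotent}
There is an integer $\nu=\nu(e,s)\geq1$ with the following property. If $C$ is a ring, $y,y'\in(C^s)^e$ satisfy $\Phi_y=\Phi_{y'}$, and $G$ is blocking, then $\prod_{\gamma\in G}\delta_\gamma^\nu=0$.
\end{Lem}
\begin{proof}
It suffices to treat the universal case, where $C$ is the quotient of $\bZ[y,y']$ by the coefficients of $\Phi_y-\Phi_{y'}$. In each residue field of $C$, unique factorization gives a permutation $\pi$ with $y_a=y'_{\pi(a)}$ for all $a$. Thus $\prod_{\gamma\in G}\delta_\gamma$ lies in every prime ideal and is nilpotent. There are finitely many $G$.
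\end{proof}

\begin{Notn}
For $q>\nu$, put $\eta(q)=2e^3s^2/\log_2(q/\nu)$.
\end{Notn}

\begin{Prop}\label{prop:matching}
Let $C$ be an $\bF_p$-algebra, and let $y,y'\in(C^s)^e$ satisfy $\Phi_y=\Phi_{y'}$. For every $q>\nu$ and every $C$-module $M$ of finite length,
\[
\left|\sum_{a=1}^e l\bigl(M/y_a^{[q]}M\bigr)-\sum_{a=1}^e l\bigl(M/(y'_a)^{[q]}M\bigr)\right|\leq\eta(q)\,l(M).
\]
\end{Prop}
\begin{proof}
Write $\theta(M)$ for the expression inside the absolute value. It is additive in direct sums. Let $m=\lfloor\log_2(q/\nu)\rfloor+1$, so that the numbers $t_i=2^i\nu$ with $0\leq i<m$ lie between $\nu$ and $q$.

Let $N$ be a module of finite length and let $\delta\in C$. The sum
\[
\sum_{i=0}^{m-1}\left(l(\delta^{t_i}N)-l(\delta^{2t_i}N)\right)
\]
telescopes, so it is at most $l(N)$. Hence for some $t=t_i$ the corresponding term is at most $l(N)/m$. By \emph{cutting $N$ along $\delta$} we mean replacing $N$ by the two pieces $\delta^tN$ and $N/\delta^tN$, for such a $t$. A cut preserves the total length. By Lemma \ref{lem:fitting}, applied to each of the $2e$ ideals in the definition of $\theta$, it changes the total value of $\theta$ by at most $2es\,l(N)/m$.

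Start with $M$ and run through the $e^2s$ elements $\gamma\in\cD$ in some order. At each stage, cut every piece obtained so far along $\delta_\gamma$; the exponent may depend on the piece. We end with pieces $M_G$ indexed by the subsets $G\subseteq\cD$, where $G$ is the set of stages at which we took the image rather than the quotient. The pieces present at each stage have total length $l(M)$, so
\[
\Bigl|\theta(M)-\sum_G\theta(M_G)\Bigr|\leq e^2s\cdot\frac{2es\,l(M)}{m}\leq\eta(q)\,l(M).
\]

It remains to see that $\theta(M_G)=0$ for each $G$. By construction, $M_G$ is a quotient of $\bigl(\prod_{\gamma\in G}\delta_\gamma^{t_\gamma}\bigr)M$ for some exponents $t_\gamma\geq\nu$, and it is killed by $\delta_\gamma^q$ for every $\gamma\notin G$. If $G$ is blocking, then $M_G=0$ by Lemma \ref{lem:nilpotent}. Otherwise there is a permutation $\pi$ such that no triple $(a,\pi(a),j)$ is in $G$. Then $M_G$ is killed by
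\[
(y_{aj}-y'_{\pi(a)j})^q=y_{aj}^q-(y'_{\pi(a)j})^q
\]
for all $a$ and $j$. So $y_a^{[q]}M_G=(y'_{\pi(a)})^{[q]}M_G$ for all $a$, and $\theta(M_G)=0$.
\end{proof}

\subsection{Models}
Put $\overline A=A/\fm^{[q]}$. This is a Gorenstein Artinian ring of dimension $q^d$ over $k$, with socle generated by $\sigma=(x_1\cdots x_d)^{q-1}$. For a finite $\overline A$-module $M$, put
\[
\rho(M)=\dim_k\sigma M,\qquad \mu(M)=\dim_kM/\fm M.
\]

\begin{Lem}\label{lem:nearlyfree}
For all finite $\overline A$-modules $M$ and $W$,
\[
\rho(M)\dim_kW\leq\dim_k(W\otimes_{\overline A}M)\leq\mu(M)\dim_kW.
\]
\end{Lem}
\begin{proof}
Choose $\rho(M)$ elements of $M$ whose multiples by $\sigma$ form a basis of $\sigma M$. The resulting map $\overline A^{\oplus\rho(M)}\to M$ is injective on the socle, hence injective. It splits because $\overline A$ is self-injective. This gives the first inequality. The second holds because $M$ is a quotient of $\overline A^{\oplus\mu(M)}$.
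\end{proof}

\begin{Def}
Let $\Phi$ be a Chow form of degree $e$ over $k$, and let $Y=(Y_{aj})$ be $es$ variables. A \emph{$q$-model} of $\Phi$ is a module $M$ over $\overline A[Y]$ that has finite dimension over $k$, is killed by the coefficients of $\Phi-\Phi_Y$, and satisfies $\rho(M)>0$. Its \emph{defect} and its \emph{value} are
\[
\epsilon(M)=\frac{\mu(M)}{\rho(M)}-1\geq0,\qquad h(M)=\frac1{\rho(M)\,q^d}\sum_{a=1}^e\dim_kM/Y_a^{[q]}M.
\]
\end{Def}

\begin{Discu}\label{discu:finite}
After a choice of basis, a $q$-model is a list of square matrices over $k$, one for each $x_i$ and each $Y_{aj}$. The conditions for these matrices to define a module killed by the coefficients of $\Phi-\Phi_Y$ are finitely many polynomial equations over $\bF_p$. They involve the matrix entries and the finitely many scalars that make up $\Phi$ modulo $\fm^{[q]}$. The numbers $\rho(M)$, $\epsilon(M)$ and $h(M)$ are determined by the size of the matrices and by the ranks of finitely many further matrices, whose entries are polynomials over $\bF_p$ in the given entries.

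In particular, all these data are defined over a finitely generated subring $\Lambda\subseteq k$. Enlarge $\Lambda$ by inverting one nonzero minor of maximal size for each of the ranks. Then every homomorphism from $\Lambda$ to a field preserves the equations and the ranks, hence the defect and the value.
\end{Discu}

\begin{Lem}\label{lem:exist}
For every Chow form $\Phi$ and every $q$, there is a sequence of $q$-models of $\Phi$ whose defects tend to $0$ and whose values tend to $h(\Phi)$.
\end{Lem}
\begin{proof}
Let $S\subseteq A^+$ be the $A$-algebra generated by the entries of the roots $y_a$, and let $r$ be its rank. For $Q=p^n$ put
\[
M_Q=F^n_*S\otimes_A\overline A,
\]
with $Y_a$ acting through $y_a\in S$. Since $k$ is perfect, for every ideal $J$ of $S$ containing $\fm^{[q]}$ we have $\dim_kM_Q/JM_Q=\dim_kS/J^{[Q]}$. This is $rQ^d(\lambda(J)+o(1))$ as $Q\to\infty$. For the ideals generated by $\fm$, by $\fm^{[q]}$, and by $\fm^{[q]}$ together with $\sigma$, the values of $\lambda$ are $1$, $q^d$ and $q^d-1$. Hence both $\mu(M_Q)$ and $\rho(M_Q)$ are $rQ^d(1+o(1))$. So $M_Q$ is a $q$-model for large $Q$, and $\epsilon(M_Q)\to0$. Finally,
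\[
\dim_kM_Q/Y_a^{[q]}M_Q=\dim_kS/(x,y_a)^{[qQ]}=r\,(qQ)^d\,(\lambda(x,y_a)+o(1)),
\]
so $h(M_Q)\to h(\Phi)$.
\end{proof}

We can now prove the main estimate.

\begin{Thm}\label{thm:unif}
Let $\Phi$ be a Chow form of degree $e$, let $q>\nu$, and let $M$ be a $q$-model of $\Phi$ of defect $\epsilon$. Then
\[
|h(M)-h(\Phi)|\leq e\epsilon+(1+\epsilon)\,\eta(q).
\]
\end{Thm}
\begin{proof}
Let $M'$ be a second $q$-model, of defect $\epsilon'$, with variables $Y'$. The tensor product $N=M\otimes_{\overline A}M'$ is a module over the quotient $C$ of $\overline A[Y,Y']$ by the coefficients of $\Phi_Y-\Phi_{Y'}$. As $k$ is algebraically closed, length over $C$ is dimension over $k$. Put $c=\rho(M)\rho(M')q^d$ and
\[
v=\frac1c\sum_a\dim_kN/Y_a^{[q]}N,\qquad v'=\frac1c\sum_a\dim_kN/(Y'_a)^{[q]}N.
\]
We have $N/Y_a^{[q]}N=(M/Y_a^{[q]}M)\otimes_{\overline A}M'$, and similarly for $Y'$. So Lemma \ref{lem:nearlyfree} gives
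\[
h(M)\leq v\leq(1+\epsilon')h(M),\qquad h(M')\leq v'\leq(1+\epsilon)h(M').
\]
Since $\dim_kN\leq\mu(M)\mu(M')q^d=(1+\epsilon)(1+\epsilon')c$, Proposition \ref{prop:matching} gives
\[
|v-v'|\leq(1+\epsilon)(1+\epsilon')\,\eta(q).
\]
Now let $M'$ run through the sequence of Lemma \ref{lem:exist}. In the limit,
\[
h(M)\leq(1+\epsilon)h(\Phi)+(1+\epsilon)\eta(q),\qquad h(\Phi)\leq h(M)+(1+\epsilon)\eta(q).
\]
The theorem follows because $h(\Phi)\leq e$.
\end{proof}

\begin{Cor}\label{cor:continuity}
If $q>\nu$ and two Chow forms $\Phi,\Phi'$ of degree $e$ are congruent modulo $\fm^{[q]}$, then $|h(\Phi)-h(\Phi')|\leq\eta(q)$.
\end{Cor}
\begin{proof}
The two forms have the same $q$-models. Apply Theorem \ref{thm:unif} to $\Phi'$ and the models of $\Phi$ given by Lemma \ref{lem:exist}.
\end{proof}

The applications use the theorem in the following form.

\begin{Cor}\label{cor:transfer}
For every $\beta>0$ there is a $q$ with the following property. Every Chow form $\Phi$ of degree $e$ over any $k$ has a $q$-model $M$ such that
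\[
|h(\Phi)-h(\Phi')|<\beta
\]
whenever $\Phi'$ is a Chow form of degree $e$, over any $k'$, that has a $q$-model with the same defect and value as $M$.
\end{Cor}
\begin{proof}
Choose $q>\nu$ with $2\eta(q)<\beta$. By Lemma \ref{lem:exist}, we can choose $M$ of defect $\epsilon$ so small that $2e\epsilon+2(1+\epsilon)\eta(q)<\beta$. Apply Theorem \ref{thm:unif} to both forms.
\end{proof}

Models can be extended along a field extension $k\subseteq k'$ without changing the defect or the value. So Corollary \ref{cor:transfer} shows that $h(\Phi)$ is unchanged by such an extension.

\section{Applications: limits and semi-continuity}\label{sec:appl}

\subsection{Closedness}

\begin{Prop}\label{prop:limit}
Fix $e$ and $s$. For $i\geq1$, let $\Phi_i$ be a transverse determinantal Chow form of degree $e$ over $k_i$, and assume that $h(\Phi_i)$ converges to $c\in\bR$. Then there is a transverse determinantal Chow form $\Phi$ of degree $e$, over some $k$, with $h(\Phi)=c$.
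\end{Prop}
\begin{proof}
Fix a non-principal ultrafilter on the set of indices; ``almost all'' refers to it. Write $A_i=k_i[[x]]$ and $K_i=\Frac(A_i)$. Let $k$ and $A^*$ be the ultraproducts of the $k_i$ and of the $A_i$. The field $k$ is algebraically closed of characteristic $p$.

\begin{Step}
We construct $\Phi$. Taking the class of each coefficient separately defines a surjective ring map $\pi:A^*\to A=k[[x]]$. Its kernel consists of the classes $(f_i)$ such that, for every $n$, we have $f_i\in(x)^n$ for almost all $i$. Let $\Phi$ be the image of $(\Phi_i)$. It satisfies the equations of Lemma \ref{lem:equations}, so it is a Chow form, and it is clearly transverse.
\end{Step}

\begin{Step}
We show that $h(\Phi)=c$. Given $\beta>0$, take $q$ and a $q$-model $M$ of $\Phi$ as in Corollary \ref{cor:transfer}. Represent the matrices of $M$ by sequences of matrices over the $k_i$. The finitely many equations and rank conditions of Discussion \ref{discu:finite} hold for almost all $i$. For these $i$, the form $\Phi_i$ has a $q$-model with the same defect and value as $M$, so $|h(\Phi_i)-h(\Phi)|<\beta$. Hence $|c-h(\Phi)|\leq\beta$.
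\end{Step}

\begin{Step}
We show that $\Phi$ is determinantal over some extension $L$ of $K$. Let $V_i\subseteq K_i$ be the valuation ring of the $(x)$-adic order $\ord$. It is a discrete valuation ring with uniformizer $x_1$. Write $\Phi_i=\det(T-\sum_ju_jZ_{ij})$ with commuting matrices $Z_{ij}$ over $K_i$. Their characteristic polynomials have coefficients in $A_i\subseteq V_i$, so they generate a finite $V_i$-algebra and preserve a lattice. After a change of basis, their entries lie in $V_i$.

Let $V^*$ be the ultraproduct of the $V_i$. It is a valuation ring, so $\fp=\bigcap_nx_1^nV^*$ is a prime ideal. Put $L=\Frac(V^*/\fp)$. We have $\fp\cap A^*=\ker\pi$, so $A$ embeds in $V^*/\fp$, and $K$ embeds in $L$. The images of the matrices $(Z_{ij})_i$ show that $\Phi$ is determinantal over $L$.
\end{Step}

\begin{Step}
We show that $L/K$ is separable. The derivation $D_j=x_j\,\partial/\partial x_j$ of $K_i$ satisfies $\ord(D_jf)\geq\ord(f)$. This is clear for $f\in A_i$, and follows in general from the quotient rule. So $D_j$ induces a derivation of $V^*$ that preserves $\fp$, and hence a derivation of $L$. We have $D_jx_j=x_j\neq0$ and $D_jx_{j'}=0$ for $j'\neq j$. Therefore $x_1,\ldots,x_d$ are $p$-independent in $L$. They form a $p$-basis of $K$ because $k$ is perfect. Thus $K$ and $L^p$ are linearly disjoint over $K^p$, which means that $L/K$ is separable; see \cite[\S 26]{Mat86}.
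\end{Step}

By Lemma \ref{lem:det}, $\Phi$ is determinantal over $K$.
\end{proof}

\begin{Thm}\label{thm:closed}
Let $R_1,R_2,\ldots$ be Noetherian local $\bF_p$-algebras of dimension $d$ such that $\ehk(R_i)$ converges to $c\in\bR$. Then there is a complete, reduced, equidimensional local $\bF_p$-algebra $R$ of dimension $d$ with $\ehk(R)=c$, and with $e(R)=e(R_i)$ for infinitely many $i$.

Consequently $\cH_{d,p}$ is closed, and each $\cH_{d,p}(e)$ is compact.
\end{Thm}
\begin{proof}
By Fact \ref{fact:mult}\ref{mult:ineq}, the integers $e(R_i)$ are bounded. Passing to a subsequence, we may assume that they all equal $e$. Proposition \ref{prop:ringToForm} gives transverse determinantal Chow forms $\Phi_i$ of degree $e$, with $s=e$, such that $h(\Phi_i)=\ehk(R_i)$. Proposition \ref{prop:limit} gives a form $\Phi$ of the same kind with $h(\Phi)=c$. Proposition \ref{prop:formToRing}, with $A_0=A$, gives $R$. For compactness, note that $\cH_{d,p}(e)\subseteq[e/d!,e]$.
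\end{proof}

\begin{Rem}\label{rem:ideals}
Let $(R,\fn)$ be a Noetherian local $\bF_p$-algebra of dimension $d$, and let $I$ be $\fn$-primary. Then $\ehk(I,R)\in\cH_{d,p}$. Indeed, we may assume that $R$ has a coefficient field $k$. The subring $R'=k+I$ is local with maximal ideal $I$, and $R/R'$ has finite dimension over $k$. So $R$ is finite over $R'$, and $R'$ is Noetherian of dimension $d$ by the Eakin--Nagata theorem \cite[Theorem 3.7]{Mat86}. Additivity gives $\ehk(R')=\ehk(I,R)$.
\end{Rem}

\subsection{Approximation by algebraic singularities}

\begin{Thm}\label{thm:dense}
Let $R$ be a Noetherian local $\bF_p$-algebra of dimension $d$, and let $\beta>0$. Then there is a reduced local ring $R'$ of dimension $d$, at a closed point of a scheme of finite type over $\overline{\bF}_p$, such that $e(R')=e(R)$ and $|\ehk(R')-\ehk(R)|<\beta$.

Consequently $\cH_{d,p}(e)$ is the closure of the set of values of such rings $R'$ of multiplicity $e$.
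\end{Thm}
\begin{proof}
Let $e=e(R)$, and take $\Phi$ over $k$ as in Proposition \ref{prop:ringToForm}. Take $q$ and $M$ as in Corollary \ref{cor:transfer}. Clearing denominators, we find $0\neq g\in A$ and matrices $W_j$ over $A$ such that
\begin{equation}\label{eq:system}
W_iW_j=W_jW_i,\qquad \det\Bigl(gT-\sum_ju_jW_j\Bigr)=g^e\,\Phi.
\end{equation}
These are polynomial equations in $g$, the entries of the $W_j$ and the coefficients of $\Phi$. Choose $n\geq e$ with $\fm^n\subseteq\fm^{[q]}$ and $g\notin\fm^n$. By Artin approximation \cite[Theorem 1.10]{Art69}, the system has a solution $(g_1,W_{1,j},\Phi_1)$ in the Henselization of $k[x]$ at the origin that agrees with the given one modulo $\fm^n$. Then $g_1\neq0$, the form $\Phi_1$ is transverse, and $M$ is a $q$-model of $\Phi_1$.

The new solution lies in an \'etale $k[x]$-algebra with a $k$-point above the origin. This algebra, the point and the solution are defined over a finitely generated subring $\Lambda\subseteq k$, and the Taylor coefficients of the solution at the point then lie in $\Lambda$. Enlarge $\Lambda$ so that it serves for $M$ as in Discussion \ref{discu:finite}, and so that some Taylor coefficient of $g_1$ is a unit. Apply a homomorphism $\Lambda\to\overline{\bF}_p$.

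We obtain a solution $(g_2,W_{2,j},\Phi_2)$ of \eqref{eq:system}, with $g_2\neq0$, in the Henselization $A_0$ of $\overline{\bF}_p[x]$ at the origin. So $\Phi_2$ is a transverse Chow form that is determinantal over $\Frac(A_0)$. It has a $q$-model with the same defect and value as $M$, whence $|h(\Phi_2)-\ehk(R)|<\beta$.

Proposition \ref{prop:formToRing} gives a reduced, local, finite $A_0$-algebra with multiplicities $e$ and $h(\Phi_2)$. This algebra descends to a finite algebra over an \'etale neighborhood of the origin. It is therefore the Henselization of a ring $R'$ as required. The last assertion follows from this and Theorem \ref{thm:closed}.
\end{proof}

\subsection{Semi-continuity}
Let $B$ be an $\bF_p$-algebra and $\Phi\in B[[x]][u,T]$ a monic form. For $\fp\in\Spec(B)$, let $\Phi(\fp)$ be the image of $\Phi$ in $\overline{\kappa(\fp)}[[x]][u,T]$. We call $\Phi$ a \emph{family of Chow forms} if every $\Phi(\fp)$ is a Chow form.

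\begin{Lem}\label{lem:specialize}
Let $\Phi$ be a family of Chow forms over $O=k[[t]]$. Then $h(\Phi((0)))\leq h(\Phi((t)))$.
\end{Lem}
\begin{proof}
The ring $P=O[[x]]$ embeds in $\overline{k((t))}[[x]]$, so $\Phi$ satisfies the equations of Lemma \ref{lem:equations}. Hence $\Phi=\Phi_y$ over a finite extension domain $S$ of $P$, say of rank $r$. Fix $q>\nu$. For $Q=p^n$ put
\[
N_Q=F^n_*S\otimes_PP/(x)^{[q]},
\]
with $Y$ acting through $y$. This is a finite $O$-module. Let $M_Q^{\mathrm{sp}}$ and $M_Q^{\mathrm{gen}}$ be its base changes to $k$ and to $\overline{k((t))}$.

Let $J\subseteq P$ be an ideal generated by monomials in $x$ and containing $(x)^{[q]}$, and let $b$ be the number of monomials in $x$ outside $J$. We apply Fact \ref{fact:mult}\ref{mult:reg} over $P$ and over the localization $P_{(x)}$, whose residue field is $k((t))$. As $F^n_*O$ is free of rank $Q$ over $O$, we get
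\begin{align*}
\dim M_Q^{\mathrm{sp}}/JM_Q^{\mathrm{sp}}&=l_P\bigl(S/(t,J)^{[Q]}S\bigr)=rQ^{d+1}(b+o(1)),\\
\dim M_Q^{\mathrm{gen}}/JM_Q^{\mathrm{gen}}&=Q\cdot l_{P_{(x)}}\bigl(S_{(x)}/J^{[Q]}S_{(x)}\bigr)=rQ^{d+1}(b+o(1)).
\end{align*}
As in Lemma \ref{lem:exist}, it follows that $\rho$ and $\mu$ are $rQ^{d+1}(1+o(1))$ for both modules. So for large $Q$ they are $q$-models of the two fibers of $\Phi$, with defects tending to $0$.

The rank of the finite $O$-module $N_Q/Y_a^{[q]}N_Q$ is at most its number of generators. Therefore $h(M_Q^{\mathrm{gen}})\leq h(M_Q^{\mathrm{sp}})+o(1)$. By Theorem \ref{thm:unif},
\[
h(\Phi((0)))\leq h(\Phi((t)))+2\eta(q).
\]
Let $q\to\infty$.
\end{proof}

\begin{Thm}\label{thm:usc}
Let $B$ be a Noetherian $\bF_p$-algebra and $\Phi$ a family of Chow forms over $B$. Then $\fp\mapsto h(\Phi(\fp))$ is upper semi-continuous on $\Spec(B)$.
\end{Thm}
\begin{proof}
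Fix $c\in\bR$ and let $U=\{\fp\mid h(\Phi(\fp))<c\}$. By the topological Nagata criterion \cite[Theorem 24.2]{Mat86}, it is enough to check that $U$ is stable under generalization, and that $U$ contains a non-empty open subset of $V(\fp)$ for every $\fp\in U$.

Let $\fp\subsetneq\fq$. Choose a discrete valuation ring that dominates $(B/\fp)_\fq$, complete it, and enlarge its residue field. This gives a map $B\to k[[t]]$ under which $(0)$ and $(t)$ contract to $\fp$ and $\fq$. Since $h$ is unchanged by field extension, Lemma \ref{lem:specialize} gives $h(\Phi(\fp))\leq h(\Phi(\fq))$. This proves the first condition.

Let $\fp\in U$ and put $\beta=c-h(\Phi(\fp))$. Take a $q$-model $M$ of $\Phi(\fp)$ as in Corollary \ref{cor:transfer}. Let $\Lambda\subseteq\overline{\kappa(\fp)}$ be a finitely generated $B/\fp$-algebra that serves for $M$ as in Discussion \ref{discu:finite}. The image of $\Spec(\Lambda)$ contains a non-empty open subset of $V(\fp)$, by Chevalley's theorem. For $\fq$ in this subset, the map $B\to\overline{\kappa(\fq)}$ extends to $\Lambda$. So $\Phi(\fq)$ has a $q$-model with the same defect and value as $M$. Hence $h(\Phi(\fq))<h(\Phi(\fp))+\beta=c$, which proves the second condition.
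\end{proof}

\end{document}
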